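# Irreducibility and algebraic independence of higher isomonodromy transcendents

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Schlesinger equations with general exponents are irreducible, in every rank and for any number of poles: their generic solution cannot be obtained from linear equations, abelian functions and nonlinear equations of lower order. For the Garnier systems and for semisimple Frobenius manifolds we prove this for *every* non-algebraic solution, under explicit conditions on its monodromy. We also prove algebraic independence theorems. In particular, the solutions that Chekhov and Mazzocco attach to points of Teichmüller space are irreducible and mutually algebraically independent.

## 1. Introduction

Chekhov and Mazzocco [CM] attach a solution of the $2\times2$ Schlesinger equations to each hyperbolic disc with $n$ orbifold points of order two. They identify its monodromy data with the Stokes matrix of a Frobenius manifold. They expect these solutions to be new transcendents, and prove that they are not algebraic [CM, §8.2]. This is a case of a basic question about isomonodromy equations: do they define new functions, or can they be reduced to simpler equations?

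### The equations

Let $n\ge3$, $B=\{u\in\mathbb C^n:u_i\ne u_j\}$ and $\partial_i=\partial/\partial u_i$. We study two families of Hamiltonian systems $\partial_iy=\xi_i(u,y)$ on smooth irreducible symplectic varieties $X$.

The *Schlesinger system* is
$$\partial_jA_i=\frac{[A_i,A_j]}{u_i-u_j}\quad(j\neq i),\qquad \sum_j\partial_jA_i=0,\qquad A_i\in\mathfrak{sl}_r .$$
We fix the adjoint orbits of $A_1,\dots,A_n$ and $-\sum A_i$. Then $X$ is a component of the variety of irreducible tuples modulo conjugation. The monodromy matrices are $M_1,\dots,M_n$ and $M_\infty=(M_1\cdots M_n)^{-1}$. For $r=2$ this is the Garnier system, which is Painlevé VI when $n=3$.

The *Frobenius system*, which governs semisimple Frobenius manifolds [Du], is
$$\partial_iV=[V_i,V],\qquad [U,V_i]=[E_{ii},V],\qquad V,V_i\in\mathfrak{so}_n,\quad U=\operatorname{diag}(u).$$
Here $X$ is an adjoint orbit of $SO_n$. The Stokes matrix $S=(s_{ij})$ of $\partial_z-U-V/z$ is upper unitriangular, and we write $s_{ji}$ for $s_{ij}$ when $i<j$. We call $S$ *indecomposable* if the graph with an edge $ij$ whenever $s_{ij}\ne0$ is connected.

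### Minimality

Put $K=\mathbb C(u)$. A solution $y$ is *generic* if $\operatorname{trdeg}_KK(y)=\dim X>0$, so that its graph is Zariski dense in $B\times X$. Generic solutions $y_1,\dots,y_k$ are *independent* if $(y_1,\dots,y_k)$ is generic for the product system. A generic solution is **minimal** if
$$\operatorname{trdeg}_LL(y)\in\{0,\dim X\}$$
for every differential field $L\supset K$ lying with $K(y)$ in a common differential field.

Minimality implies irreducibility in the following strong sense.

> A minimal solution is not algebraic over any finite tower of differential extensions of $K$ in which each step either has transcendence degree less than $\dim X$ or is strongly normal.

Strongly normal extensions include solving linear systems of any order and substituting into abelian functions. To prove the statement, take the step $E\subset F$ at which $y$ passes from generic to algebraic. It cannot be of the first kind. If it is strongly normal, take a copy $F'$ of $F$ algebraically independent from $F(y)$ over $E$. Then $y$ is generic over $F'$, and $FF'$ is generated over $F'$ by finitely many constants. Adjoining them one at a time gives steps of the first kind, a contradiction.

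### Results

"Very general" means outside countably many proper analytic subvarieties.

**Theorem A.** Let $r\ge2$ and $n\ge3$. For the spectra of $M_1,\dots,M_n,M_\infty$ in a nonempty Zariski open set, the very general solution of the Schlesinger system is generic, and every generic solution is minimal. Here $\dim X=(n-1)r^2-(n+1)r+2$.

**Theorem B.** Let $r=2$, with arbitrary exponents. Suppose that $n\ge4$, or that $n=3$ and $M_1,M_2,M_3$ are traceless. Let $y$ be a solution for which none of $M_1,\dots,M_n,M_\infty$ is $\pm1$. Suppose its monodromy group is neither reducible nor dihedral, that is, it acts irreducibly on $\mathfrak{sl}_2$. Then $y$ is either algebraic, or minimal of transcendence degree $2n-4$.

**Theorem C.** Let $V$ solve the Frobenius system, with $S$ indecomposable. Suppose that $V$ and $S^{-1}S^T$ have centralizers of the same dimension in $\mathfrak{gl}_n$. (This is automatic if no two eigenvalues of $V$ differ by a nonzero integer.) Then $V$ is algebraic or generic. If it is generic and $\operatorname{rank}(S+S^T)\ge3$, it is minimal.

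For $r=2$ and traceless $M_1,\dots,M_n$, define $S$ by $s_{ij}=-\operatorname{tr}M_iM_j$. We say that these systems and the Frobenius systems are *of Stokes type*.

**Theorem D.** Consider minimal solutions given by Theorems A–C, with the same $n$.

1. If they are pairwise independent, they are independent.
2. Two of Stokes type are independent unless their Stokes matrices are conjugate by a diagonal matrix with entries $\pm1$.
3. A finite independent family remains minimal and independent as a family of functions of one variable $u_i$, when the other poles are frozen at very general values.

**Corollary E.**

1. Every Teichmüller solution of [CM] is minimal of transcendence degree $2n-4$. Those with distinct matrices of geodesic functions $(G_{ij})$ are independent.
2. The solution $V$ given by the quantum cohomology of $\mathbb P^d$, $d\geq2$, is minimal of transcendence degree $\lfloor d^2/2\rfloor$.

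### Previous results

For Painlevé VI, where $\dim X=2$, irreducibility is due to Watanabe [Wa], following the method of Nishioka and Umemura. Cantat and Loray [CL] computed its Galois groupoid from the braid group action. Algebraic independence for generic parameters is due to Nagloo and Pillay [NP] and Nagloo [Na].

For $\dim X>2$ I know of no previous irreducibility theorem for these systems. Reductions and classical solutions were constructed in [Maz, DM]. Finite braid orbits were classified in [LLL, BM] for $SL_2$ and in [St] for Stokes matrices. Zariski closures of infinite orbits in $SL_2$ character varieties were studied in [GT]. Such closures do not directly control algebraic relations among solutions, because the Riemann–Hilbert map is transcendental.

Mazzocco [Maz, §1] conjectured that Garnier solutions with irreducible monodromy and no scalar local monodromy are algebraic or non-classical. She also expected each Garnier system to be more transcendental than the preceding one. Theorems B and D(3) prove the first statement for all monodromy groups except the dihedral ones, which I do not treat. They also prove the second, in the sense of minimality.

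Replacing Dehn twists by Hamiltonian flows is Goldman's idea [Go2]. Proving irreducibility through an infinite-dimensional Lie algebra follows Malgrange, Casale [Ca] and [CL]. Here we make the twists act on jets of solutions. Each twist then yields both its action variables and a quadratic form in them, and these functions generate all formal Hamiltonians.

## 2. Twists

Every solution continues meromorphically to the universal cover $\tilde B$ [Mal, Mi]. Let $\mathcal X$ be the set of these solutions. For $u\in\tilde B$, evaluation identifies the set $\mathcal X_u$ of solutions regular at $u$ with $X$. Any two solutions lie in a common $\mathcal X_u$. So these charts make $\mathcal X$ a connected holomorphic symplectic manifold, on which the pure braid group acts. When $u$ is fixed we identify $X$ with $\mathcal X_u$.

An *arc* is an isotopy class of embedded arcs joining two of the $n$ marked points. Two arcs are *adjacent* if they share one endpoint and are otherwise disjoint. Let $T_\gamma$ be the square of the Dehn twist along the curve surrounding $\gamma$. This pure braid can be realized by moving either endpoint of $\gamma$ alone.

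After rescaling the symplectic form, each arc has the following data: an analytic set $\Delta_\gamma\subset\mathcal X$, multivalued Poisson commuting functions $\theta_\gamma=(\theta_1,\dots,\theta_p)$ on its complement, and a nondegenerate real quadratic form $Q$. Let $\Phi_t$, $t\in\mathbb C^p$, be the joint local flow of the $\theta_i$. These data have two properties.

**(T1)** The span $\mathcal H_\gamma$ of $1,\theta_1,\dots,\theta_p,Q(\theta)$ is independent of the branch. Pure braids permute these spaces as they permute the arcs.

**(T2)** Each point outside $\Delta_\gamma$ has a neighbourhood and an $\varepsilon>0$ such that, on this neighbourhood,
$$T_\gamma^N(x)=\Phi_{N\nabla Q(\theta(x))-k}(x)$$
whenever $N\in\mathbb Z$, $k\in\mathbb Z^p$ and $|N\nabla Q(\theta(x))-k|<\varepsilon$.

These properties pass to products of systems: concatenate the $\theta$'s and add the $Q$'s. We now derive them from known results.

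### Schlesinger systems

Assume that $r=2$ or that all local monodromies have distinct eigenvalues. Let $\mathcal X^\circ$ be the set of solutions with irreducible monodromy and no scalar local monodromy. In our applications it is nonempty, hence open and dense. Let $\mathcal M$ be the smooth variety of irreducible representations with the corresponding local conjugacy classes. We use the Riemann–Hilbert correspondence in the following form [Hi, IIS, In, Mal].

**(RH)** The monodromy map $\mathcal X^\circ\to\mathcal M$ is an equivariant symplectic open embedding. The image of $\mathcal X^\circ\cap\mathcal X_u$ is the complement of a proper analytic subset in a component of $\mathcal M$.

The standard arc $(i,j)$, $i<j$, has monodromy $M_iM_j$. A braid change of generators turns any arc into $(1,2)$, and any adjacent pair into $(1,2),(1,3)$.

For $\gamma=(1,2)$, let $\Delta_\gamma$ be the set where $g=M_1M_2$ has a repeated eigenvalue. Elsewhere write $g=\operatorname{diag}(e^{2\pi i\theta_j})$ with $\sum_{j=1}^r\theta_j=0$, and take $p=r-1$. By Goldman's formula [Go1], $\Phi_t$ conjugates $M_1,M_2$ by $\operatorname{diag}(e^{2\pi it_1},\dots,e^{2\pi it_{r-1}},1)$ and fixes the other $M_j$. The twist $T_\gamma$ does the same with $g^2$. Thus (T1) and (T2) hold with $Q=\sum_{j=1}^r\theta_j^2$. Indeed, (T2) holds on $\mathcal X^\circ$ by (RH), and everywhere by continuity.

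For $r=2$ we write $f_\gamma=\operatorname{tr}g$.

### Stokes matrices

The Dubrovin–Ugaglia bracket [Ug], [CM, §2.1] has the following properties. For $i<j<k$ and $(a,b,c)=(s_{ij},s_{jk},s_{ik})$,
$$\{a,b\}=ab-2c,\qquad\{b,c\}=bc-2a,\qquad\{c,a\}=ca-2b.\tag{1}$$
Also $\{s_{ij},s_{kl}\}=0$ if $i<j<k<l$ or $i<k<l<j$.

View $S+S^T$ as the Gram matrix of a basis $e_1,\dots,e_n$. The braid generator $\sigma_i$ acts by the Poisson map
$$(e_i,e_{i+1})\mapsto(s_{i,i+1}e_i-e_{i+1},\,e_i).$$
These mutations preserve indecomposability and the rank of $S+S^T$. An arc $\gamma$ with half twist $\beta^{-1}\sigma_i\beta$ determines, up to sign, the function $f_\gamma=(\beta S)_{i,i+1}$. Every entry above the diagonal, in every mutated basis, is such a function.

Write $f=s_{i,i+1}=2\cos\pi\theta$, and let $\Delta_\gamma=\{f=\pm2\}$. On each pair $(s_{ik},s_{i+1,k})$ with $k\ne i,i+1$, the mutation acts by
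$$\sigma=\begin{pmatrix}f&-1\\1&0\end{pmatrix},$$
with eigenvalues $e^{\pm\pi i\theta}$. By (1), $\{f,\cdot\}$ acts by $\sigma^{-1}-\sigma$. Neither changes the other entries. So, after rescaling, the flow of $\theta$ has eigenvalues $e^{\pm2\pi it}$, and $\sigma_i^4$ is its time $2\theta$ map. We also see:

**(P)** If $S$ is indecomposable and periodic under $\sigma_i$, then $\theta\in\mathbb Q$.

For the Frobenius system on all of $\mathfrak{so}_n$ we use three known facts.

- The map $V\mapsto S$ is holomorphic, and Poisson up to a constant [Ug, Bo].
- Analytic continuation acts on $S$ by mutations, up to signs which cancel in $\sigma_i^4$ [Du].
- If the eigenvalues of $V$ are distinct modulo $\mathbb Z$, then they and $S$ determine the solution [JMU].

Hence (T1) and (T2) hold with $Q=\theta^2$. Indeed, (T2) holds on a dense set by the third fact, hence everywhere, hence on each adjoint orbit.

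For $r=2$ and traceless $M_i$, the map $S$ is Poisson up to a constant by [CM, Lemma 4.2]. It is equivariant because $M_iM_jM_i^{-1}=s_{ij}M_i-M_j$. The two descriptions of the twists agree under $\theta=2\theta_1+1$.

## 3. A criterion for minimality

### From twists to vector fields

A *slice* $B'\subset B$ is obtained by freezing some of the poles, possibly none but not all. An arc is *mobile* if one of its endpoints is not frozen.

Let $J^mX$ be the variety of $m$-jets of maps $(\mathbb C,0)\to X$. Vector fields on $X$ prolong to $J^mX$, compatibly with brackets. A closed subvariety $R\subset B'\times J^mX$ is *invariant* if the prolonged fields $\partial_i+\xi_i$ are tangent to it for all unfrozen $i$. Its fibre $R_u$ is then preserved by $T_\gamma^N$ for mobile $\gamma$, wherever this map is defined in the chart $\mathcal X_u$. We write $v_h$ for the Hamiltonian field of $h$ and for its prolongations.

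Fix $x\notin\Delta_\gamma$. Put $\alpha=\nabla Q(\theta(x))$ and $\ell=\nabla Q(\theta)-\alpha$. Consider the germs at $x$
$$\Psi_{t,\tau}(x')=\Phi_{t+\tau\ell(x')}(x'),\qquad |t|<\varepsilon,\quad\tau\in\mathbb C.$$
Since $\ell(x)=0$, their $m$-jets are holomorphic in $t$ and polynomial in $\tau$. By (T2), $T_\gamma^N=\Psi_{N\alpha-k,N}$ as germs when $|N\alpha-k|<\varepsilon$. The derivatives of $\Psi$ at $(t,\tau)=0$ are $v_{\theta_i}$ and $\sum\ell_iv_{\theta_i}$. They span the Hamiltonian fields of $\mathcal H_\gamma$.

Call $x$ *irrational* if $\alpha$ is real and $1,\alpha_1,\dots,\alpha_p$ are linearly independent over $\mathbb Q$.

**Lemma 1.** Let $x$ be irrational. Let $F(t,\tau)$ be a polynomial in $\tau$ with coefficients holomorphic near $t=0$. If $F(N\alpha-k,N)=0$ whenever $N\alpha-k$ is small, then $F=0$.

*Proof.* For any small real $t$, Kronecker's theorem gives $N\to\infty$ and $k$ with $N\alpha-k\to t$. So the leading coefficient vanishes for real $t$, hence identically. ∎

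A *real point* of $\theta$ on a variety is a smooth point at which $\theta$ is real and is a submersion on that variety. Near it the real points form a copy of $\mathbb R^p\times\mathbb C^e$. Every proper analytic subset is nowhere dense in this set.

**Lemma 2.** Let $R$ be invariant, $\gamma$ mobile and $h\in\mathcal H_\gamma$.

1. At a point of $R_u$ lying over an irrational point, $v_h$ is in the Zariski tangent space of $R_u$.
2. If $\theta_\gamma$ has a real point on a component $R'$ of $R_u$, then $v_h$ is tangent to $R'$ everywhere over $X\setminus\Delta_\gamma$.

*Proof.* Let $\varphi\in R_u$ lie over an irrational point, and let $q$ be a regular function near $\varphi$ vanishing on $R_u$. Lemma 1 applies to $F(t,\tau)=q(\Psi_{t,\tau}\circ\varphi)$. Differentiating at $(0,0)$ gives (1).

The points over irrational points are dense among the real points of $R'$. So tangency holds on an open subset of $R'$. It extends by analytic continuation, using (T1). ∎

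**Lemma 3.** Let $p=1$. If $f_\gamma$ is nonconstant on an irreducible algebraic subvariety $Z'\subset X$, then $\theta_\gamma$ has a real point on $Z'$.

*Proof.* Bounded holomorphic functions on the smooth locus of $Z'$ are constant, and $\mathbb C\setminus[-1,1]$ is biholomorphic to a bounded domain. So the image of this locus under $f_\gamma$ meets $[-1,1]$. The image is open, and the critical values are countable. Hence some regular value in $(-2,2)$ is attained. ∎

### Large systems

Let $\mathfrak g_x$ be the Lie algebra of germs at $x$ generated by the $\mathcal H_\gamma$ with $x\notin\Delta_\gamma$. Call a system **large** if:

**(L1)** every $\theta_\gamma$ has a real point in every chart $\mathcal X_u$;

**(L2)** for some $x$, the algebra $\mathfrak g_x$ is *dense*, meaning that it realizes all finite jets of functions at $x$.

Iterated brackets of a given shape, formed from given spaces $\mathcal H_\gamma$, span a local system of functions outside finitely many $\Delta_\gamma$. For any finite sum of these local systems, the dimension of the space of $m$-jets is maximal outside a proper analytic subset. So all these dimensions are maximal at a very general point. In particular, (L2) then holds at a very general point.

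Let $\mathfrak g^k\subset\operatorname{Sym}^kT_x^*X$ consist of the degree $k$ terms of the elements of $\mathfrak g_x$ that vanish to order at least $k$. Let $W_\gamma\subset\mathfrak g^1$ be the span of the $d\theta_i$.

**Lemma 4.**

1. Suppose $\theta_\gamma$ is a submersion at $x$, and $h\in\mathfrak g_x$. Take the degree $k$ Taylor term of $t\mapsto h(\Phi_tx)$, or of any of its derivatives. Evaluated at $t=d\ell(x)$, it lies in $\mathfrak g^k$.
2. If $\operatorname{Sym}^2W,\operatorname{Sym}^2W'\subset\mathfrak g^2$ and $\{W,W'\}\ne0$, then $\operatorname{Sym}^2(W+W')\subset\mathfrak g^2$.
3. If $\mathfrak g^1$ and $\mathfrak g^2$ are full and $\mathfrak g^3\neq0$, then $\mathfrak g_x$ is dense.

*Proof.* (1) The algebra is stable under the $v_{\theta_i}$ and under $\sum\ell_iv_{\theta_i}$. Since $v_{\theta_i}\ell_j=0$,
$$\Big(\sum\ell_iv_{\theta_i}\Big)^kh=\sum\ell_{i_1}\cdots\ell_{i_k}\,v_{\theta_{i_1}}\cdots v_{\theta_{i_k}}h .$$

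(2) Use $\{w^2,w'^2\}=4\{w,w'\}ww'$ for general $w\in W$ and $w'\in W'$.

(3) Each $\operatorname{Sym}^k$ is irreducible under $\mathfrak g^2=\mathfrak{sp}$, and $\{\operatorname{Sym}^3,\operatorname{Sym}^k\}\neq0$. Induct on $k$. ∎

By (1), $\mathfrak g^3\neq0$ as soon as some $h(\Phi_tx)$ is not a polynomial of degree at most two in $t$.

**Lemma 5.** For a large system, any slice and very general $x$, the subalgebra $\mathfrak n_x\subset\mathfrak g_x$ generated by the mobile arcs is dense.

*Proof.* Fix any arc $\gamma$. By (L1) and Baire's theorem, there is a very general point $x$ that is irrational for $\gamma$. The twist $T_\gamma$ permutes the mobile arcs. So for $h\in\mathfrak n_x$ we have $h\circ T_\gamma^N\in\mathfrak n_x$ whenever $N\alpha-k$ is small.

Apply Lemma 1 to $\lambda(h\circ\Psi_{t,\tau})$, where $\lambda$ is a linear form on $m$-jets that kills $\mathfrak n_x$. It follows that the $m$-jets of $\{\mathcal H_\gamma,\mathfrak n_x\}$ are $m$-jets of elements of $\mathfrak n_x$. This is an equality of dimensions of jet spaces, so it holds at every very general point.

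At such a point, the closure of $\mathfrak n_x$ in formal power series is therefore stable under $\mathfrak g_x$. It contains a function $\theta$ with $d\theta\neq0$, and $\{\theta,\mathfrak g_x\}$ is dense. ∎

**Proposition 6.** Let $X=X_1\times\dots\times X_k$ be a product of large systems. Let $R\subset B'\times J^mX$ be irreducible and invariant, and suppose it dominates $B'\times X$. Take $u$ general and $x=(x_1,\dots,x_k)$ very general. Then every finite jet of a function on $X_j$ at $x_j$ is realized by a germ $h$ such that $v_h$ is tangent to $R_u$ over a neighbourhood of $x$.

*Proof.* For general $u$, each component of $R_u$ dominates $X$. By (L1) and generic smoothness, it has a real point for every arc. By Lemma 2, the Lie algebra of Hamiltonians whose fields are tangent to $R_u$ contains, for each mobile arc, the components of each $\theta^{(j)}$ and the sum $\sum_jQ^{(j)}(\theta^{(j)})$.

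So for each $h\in\mathfrak n_{x_j}$ it contains $h$ plus a function of the other factors. Bracketing with a component $\theta$ of some $\theta^{(j)}$ shows that it contains $\{\theta,\mathfrak n_{x_j}\}$. This space is dense by Lemma 5. ∎

**Theorem 7.** Over any slice, the following hold for large systems.

1. The very general solution of a product of them is generic.
2. Every generic solution of one of them is minimal.
3. Pairwise independent generic solutions are independent.

Moreover, a generic solution of a product over $B$ is generic on a very general one-dimensional slice.

*Proof.* (1) A rational first integral $H$ that is not constant has $d_XH\ne0$. The hyperplanes $\ker d_XH$ define an invariant subvariety of $B'\times TX$. By Proposition 6, applied to Hamiltonians with a critical point at $x$, a very general such hyperplane is stable under $\bigoplus\mathfrak{sp}(T_{x_j}X_j)$. This is impossible. Finally, an algebraic foliation without nonconstant rational first integrals has Zariski dense very general leaves [Bon].

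(2) Write $K$ for $\mathbb C(B')$. Suppose $0<e=\operatorname{trdeg}_LL(y)<\dim X$.

We first reduce to the case where $L$ is a finitely generated field. Let $(q_a)$ be a $\mathbb C$-basis of the coordinate ring of an affine open subset of $X$. Choose among the $q_a(y)$ an $L$-basis $(q_b(y))$ of $L[y]$. Write $q_a(y)=\sum c_{ab}q_b(y)$, and put $L_0=K(c_{ab})$. Then $L[y]=L\otimes_{L_0}L_0[y]$, so $e$ is unchanged on replacing $L$ by $L_0$.

The field $L_0$ lies in the field generated over $K$ by the coefficients of finitely many generators of the ideal of $y$. So it is finitely generated. Since $K[y]$ is stable under the derivations, differentiating gives $\sum(\partial_ic_{ab})q_b(y)\in L_0[y]$. Hence $\partial_ic_{ab}\in L_0$, and $L_0$ is a differential field.

We may thus write $L=\mathbb C(P)$ and $L(y)=\mathbb C(Y)$, where $P$ is a variety over $B'$ and $Y\subset P\times X$ is locally closed. After shrinking, $P$ is smooth, $Y\to P$ is smooth of relative dimension $e$, and the derivations are regular vector fields compatible with this map.

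Put $m=\dim P$. Let $J$ be the irreducible variety of pairs $(c,\varphi)$ with $c\in P$ and $\varphi\in J^mY_c$. Let $R$ be the closure of its image in $B'\times J^mX$. The local flows carry fibres $Y_c$ to fibres, so $R$ is invariant. It dominates $B'\times X$ because $y$ is generic.

Choose $(c,\varphi)$ over a point $(u,x)$ as in Proposition 6, such that $\varphi'(0)\ne0$ and $J\to R$ is a submersion there onto the smooth locus. Choose a germ $q$ at $x$ that vanishes on $Y_c$ and has $dq\neq0$. Define, near $\varphi$,
$$\nu:J^mX\to\mathbb C[z]/z^{m+1},\qquad \nu(\psi)=q\circ\psi .$$
This map vanishes on the fibre of $J$ over $c$. So $d\nu$ has rank at most $\dim P=m$ on the tangent space of $R$.

On the other hand, $d\nu(v_h)=\{h,q\}\circ\varphi$. Since $dq\ne0$ and $\varphi'(0)\ne0$, this takes every value as the jet of $h$ varies. By Proposition 6 the rank is $m+1$, a contradiction.

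(3) Let $y_1,\dots,y_k$ be a smallest dependent subfamily, ordered so that $X_k$ has least dimension. Put $X'=\prod_{j<k}X_j$. By (2), the closure $Z$ of the graph of $(y_1,\dots,y_k)$ is generically finite over $B'\times X'$.

Push the kernels of $TZ_u\to TX_k$ forward to $TX'$. They define an irreducible invariant subvariety of $B'\times TX'$. Its general fibre is a finite union of linear subspaces of codimension $\dim X_k$. By Proposition 6, each subspace is stable under $\bigoplus_{j<k}\mathfrak{sp}(T_{x_j}X_j)$. So it is a sum of some of the $T_{x_j}X_j$. By the choice of $X_k$, exactly one summand $j$ is omitted. Thus, for some $j$, the maps from $Z$ to $B'\times X_j$ and $B'\times X_k$ generically have the same tangent kernel. Hence $y_j$ and $y_k$ are dependent.

For the last assertion, let $u_i$ be the unfrozen pole and $X^0\subset X$ an affine open subset. Take finitely many elements of a fixed basis of $\mathbb C[u_i]\otimes\mathbb C[X^0]$. Their Wronskian with respect to $\partial_i+\xi_i$ is a regular function on $B\times X^0$. It is nonzero, since slices have generic solutions by (1). So it is nonzero along a generic solution $y$. On a very general slice, all these countably many Wronskians are nonzero along $y$. Hence $y$ satisfies no algebraic relation there. ∎

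Theorem D(1) and D(3) will follow once we prove largeness in each case.

### Setup for individual solutions

Let $Z\subset B\times X$ be the Zariski closure of the graph of a solution $y$. It is invariant. Choose $u$ such that $(u,y(u))$ is a smooth point of $Z$. Let $Z'$ be the component of $Z_u$ through $y(u)$. Then $\dim Z'=\operatorname{trdeg}_KK(y)$.

Call a function *good* if its Hamiltonian field is tangent to $Z'$. Good functions form a Poisson algebra. When $p=1$, Lemmas 2 and 3 give:

**(G)** If $f_\gamma$ is nonconstant on $Z'$, it is good.

## 4. Systems of Stokes type

In this section $y$ is a solution at which $S$ is indecomposable and $dS$ is injective. We normalize the bracket as in (1).

**Proposition 8.** The solution $y$ is algebraic or generic.

*Proof.* Suppose $\dim Z'>0$. Then some $s_{ij}$ is nonconstant on $Z'$. Write $a\sim b$ if $a=b$ or $s_{ab}$ is good. By (1) this is an equivalence relation. Let $I$ be the class containing $i$ and $j$.

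Let $k\notin I$. For $a\in I$, the function $s_{ak}$ is not good, so it is constant on $Z'$ by (G). For distinct $a,b\in I$ we therefore have $\{s_{ab},s_{ak}\}=0$ on $Z'$. That is,
$$s_{ab}s_{ak}=2s_{bk}\quad\text{on }Z'.$$
Taking $(a,b)=(i,j)$ gives $s_{ik}=0$. Then $s_{bk}=0$ for all $b\in I$. By indecomposability, $I$ must contain every index.

So all entries are good. Their differentials span $T_y^*X$, hence $Z'=X$. ∎

**Proposition 9.** If $\dim X>0$ and $\operatorname{rank}(S+S^T)\ge3$ at $y$, the system is large.

*Proof.* The hypotheses are preserved by mutation, so each step below applies in every mutated basis.

*Step 1: no entry is constant on $X$.* If $s_{ij}$ is constant, (1) gives $s_{ij}s_{ik}=2s_{jk}$ and $s_{ij}s_{jk}=2s_{ik}$ for all other $k$. By indecomposability, $s_{ij}=\pm2$ and $s_{jk}=\pm s_{ik}$. Then $\{s_{ik},s_{jk}\}=0$, which gives $s_{ik}^2=4$. So every entry sharing an index with a constant entry is constant. Hence all entries are constant, a contradiction. Lemma 3 now gives (L1).

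*Step 2: $\{s_{ij},s_{jk}\}\not\equiv0$ for distinct $i,j,k$.* Otherwise $2s_{ik}=s_{ij}s_{jk}$, so $s_{ik}$ also commutes with $s_{ij}$. Then $s_{ij}s_{ik}=2s_{jk}$, and $(s_{ij}^2-4)s_{jk}=0$. This contradicts Step 1.

At a very general point the $ds_{ij}$ span the cotangent space. They lie in $\mathfrak g^1$, and their squares lie in $\mathfrak g^2$. By Step 2 and Lemma 4(2), $\mathfrak g^2$ is full.

*Step 3: for some $k\geq 3$, the Gram determinant $G_k$ of $e_1,e_2,e_k$ is not identically zero.* Let $w_k$ be the projection of $e_k$ orthogonal to $e_1,e_2$. Then $G_k=(4-s_{12}^2)(w_k,w_k)$. For $3\le k<l$ we have $\{s_{kl},s_{12}\}=0$, and $\{s_{kl},s_{ak}\}=2s_{al}-s_{kl}s_{ak}$ for $a=1,2$. It follows that
$$\{s_{kl},(w_k,w_k)\}=4(w_k,w_l)-2s_{kl}(w_k,w_k).$$
If all $G_k$ vanished, all $(w_k,w_l)$ would vanish, and the rank would be at most two.

*Step 4: branching.* Fix such a $k$. Follow the flow of $a=s_{1k}$ from a very general point, and put $b=s_{12}=2\cos\pi\eta$. By (1), $a$ and $G_k$ are constant along the flow, and
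$$b(t)=c_+e^{\rho t}+c_-e^{-\rho t},\quad \rho^2=a^2-4,\qquad \dot b^2=(4-a^2)(4-b^2)-2G_k .$$
The function $b(t)$ is nonconstant by Step 2, and $\pm2$ are not critical values of it. It is a covering over the complement of $0$ and its at most two critical values. Therefore:

**(Br)** The local inverse $t(\eta)$ continues analytically to every integer $\eta$, and $dt/d\eta=0$ there.

If $\eta$ were a polynomial $F(t)$, the identity $F'(t(\eta))\,t'(\eta)=1$ would contradict (Br). So $\mathfrak g^3\neq0$, and Lemma 4(3) gives (L2). ∎

*Proof of Theorem C.* By [Bo, Theorem 1 and §2], the Stokes map extends to a Poisson map from $\mathfrak{gl}_n$ to the dual Poisson–Lie group. The symplectic leaf through the image of $V$ has the dimension of the conjugacy class of $S^{-1}S^T$. The image of the tangent space of the $GL_n$-orbit of $V$ contains the tangent space of that leaf. By hypothesis these two tangent spaces have the same dimension. So the differential is injective on the first, and hence on $T_VX$. Apply Propositions 8 and 9 and Theorem 7. ∎

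*Proof of Theorem D(2).* Let $y_1,y_2$ be dependent. By minimality, the closure $Z$ of the graph of $(y_1,y_2)$ is generically finite over both $B\times X_1$ and $B\times X_2$. For general $u$, the component $Z'$ of $Z_u$ through $(y_1(u),y_2(u))$ is generically étale over both factors. Fix an arc $\gamma$, and write $\theta,\theta'$ for its functions on the two factors.

*Claim.* For suitable branches, $\theta'=\kappa\theta+c$ on $Z'$, with $\kappa,c\in\mathbb Q$ and $\kappa\ne0$. With the normalization of (T2), the field $v_\theta+\kappa v_{\theta'}$ is tangent to $Z'$.

By Lemma 3, $\theta$ has real points on $Z'$. We can choose one near which:

- $Z$ has finite fibres over $B\times X_1$;
- $Z_u$ coincides with $Z'$ and is étale over both factors;
- $\theta'$ is defined and submersive, and the second Stokes matrix is indecomposable.

Let $(x,x')\in Z'$ be nearby, with $\theta(x)$ rational. By (T2), some $T_\gamma^N$ fixes $x$. All the solutions $(x,T_\gamma^{jN}x')$ have their graphs in $Z$, so there are finitely many of them. By (P), $\theta'(x')$ is rational. Thus $\theta'$ is locally constant on the rational level sets of $\theta$. It follows that $\theta'$ is a holomorphic function of $\theta$, real for real $\theta$.

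If $1,\theta,\theta'$ were linearly independent over $\mathbb Q$ at a real point, Lemma 2(1) would make $v_{\theta'}$ tangent to $Z'$ there. This is impossible, since $Z'$ is étale over $X_1$. So one rational linear relation holds for uncountably many values of $\theta$, hence identically. This gives $\theta'=\kappa\theta+c$.

Let $q$ be a common denominator of $\kappa$ and $c$. At a point where $\theta$ is real and irrational, choose $N,k$ with $2N\theta-k\to t$, for any small real $t$. By (T2), the images of the point under $T_\gamma^{qN}$ converge to its image under $\Phi_{(qt,q\kappa t)}$. This gives the tangency. Analytic continuation completes the proof of the claim.

Now fix any arc $\delta$, with relation $\eta'=\kappa\eta+c$. Make $\delta$ the arc $(1,2)$, and apply the claim to the arc $(1,k)$ of Step 4. Along the resulting flow on $Z'$, the function $f'_\delta$ of the second factor is entire in $t$, by (1). It satisfies
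$$f_\delta'(t(\eta))=2\cos\pi(\kappa\eta+c).$$
By (Br), $\sin\pi(\kappa\eta+c)=0$ for every integer $\eta$. So $\kappa\mathbb Z+c\subset\mathbb Z$. Exchanging the two factors gives equality. Hence $\kappa=\pm1$, $c\in\mathbb Z$, and $f_\delta'=\pm f_\delta$ on $Z'$.

In particular $s'_{ij}=\epsilon_{ij}s_{ij}$ with $\epsilon_{ij}=\pm1$. After conjugating by a diagonal sign matrix, we may assume $\epsilon_{i,i+1}=1$. For $k>i+1$, the mutated entry $s_{i,i+1}s_{ik}-s_{i+1,k}$ is also preserved up to sign. No entry vanishes identically, so $\epsilon_{ik}=\epsilon_{i+1,k}$. Thus all the signs are $1$. ∎

## 5. Garnier systems

We prove Theorem B.

Suppose first that $M_1,\dots,M_n$ are traceless. The span of the $M_i$ in any connected component of the graph of $S$ is stable under the monodromy group. By irreducibility on $\mathfrak{sl}_2$, the matrix $S$ is indecomposable and the $M_i$ span $\mathfrak{sl}_2$. So $S+S^T$ has rank three. A spanning family is determined infinitesimally by its Gram matrix, up to $\mathfrak{so}_3$. Hence $dS$ is injective at $y$, by (RH). Section 4 applies.

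From now on let $n\geq4$, and suppose that some $M_i$ with $i\le n$ has nonzero trace.

### A trace formula

Suppose $f_{12}$ is nonconstant on the variety under consideration, which will be $Z'$ or $X$. At a general point write $M_1M_2=\operatorname{diag}(\lambda,\lambda^{-1})$. Put $A=M_1$, $a=\operatorname{tr}M_1$ and $b=\operatorname{tr}M_2$. Then
$$A_{12}A_{21}\ne0,\qquad A_{11}-A_{22}=\frac{af_{12}-2b}{\lambda-\lambda^{-1}}.\tag2$$
The inequality holds because a triangular $A$ would force $\lambda$ into a finite set. The difference $A_{11}-A_{22}$ is nonconstant unless $a=b=0$.

Let $C=M_k$ with $k\ge3$. Along the flow of $\gamma=(1,2)$,
$$f_{1k}=(A_{11}C_{11}+A_{22}C_{22})+A_{12}C_{21}z+A_{21}C_{12}z^{-1},\qquad z=e^{2\pi it}.\tag3$$

Suppose $\lambda$ is not a root of unity. Consider a tangent vector to $X$ killed by $df_{12}$ and by $df_\delta$ for all arcs $\delta=T_\gamma^N(1,k)$. By (2) it can be represented with $\dot M_1=\dot M_2=0$. The three coefficients in (3) are stationary. So for each $k$,
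$$\dot C=\operatorname{diag}(w,-w),\qquad (A_{11}-A_{22})w=0,\qquad(C_{11}-C_{22})w=0.\tag4$$
The last equation comes from $\det C=1$.

### A non-algebraic solution is generic

Suppose $\dim Z'>0$. The traces of the $M_i$ and $M_iM_j$ determine an irreducible representation up to finitely many choices. So some $f_\gamma$ is nonconstant on $Z'$. By (G), (2) and (3):

$(*)$ If $f_{12}$ is nonconstant and $f_{1k}$ is constant on $Z'$, then $M_k$ commutes with $M_1M_2$ on $Z'$.

We claim that some nonconstant $f_\gamma$ belongs to an arc having an endpoint of nonzero trace. Suppose not. Choose generators with $f_{12}$ nonconstant and $\operatorname{tr}M_n\ne0$. Then $M_1,M_2$ are traceless, hence antidiagonal by (2). The function $f_{1n}$ is constant, so $M_n$ is diagonal by $(*)$, and it is not scalar.

Let $2<l<n$. If $f_{1l}$ is constant, $M_l$ is diagonal. Otherwise, $(*)$ applied to the arcs $(1,l)$ and $(1,n)$ shows that $M_1M_l$ commutes with $M_n$, so it is diagonal. The monodromy is therefore dihedral on a dense subset of $Z'$. This is impossible, because irreducibility on $\mathfrak{sl}_2$ is an open condition which holds at $y$.

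So we can choose generators with $f_{12}$ nonconstant and $(a,b)\ne(0,0)$. If $f_{1k}$ were constant, $(*)$ would give $C=\operatorname{diag}(\mu,\mu^{-1})$ with constant $\mu\ne\pm1$. But then
$$2f_{1k}=a(\mu+\mu^{-1})+(A_{11}-A_{22})(\mu-\mu^{-1})$$
is nonconstant by (2). So every $f_{1k}$ is nonconstant, hence good. The same argument applies to the arcs $T_\gamma^N(1,k)$.

By (2) and (4), the differentials of these good functions and of $f_{12}$ span $T^*X$ at a very general point of $Z'$. Therefore $Z'=X$.

### The system is large

Let $\mathcal C_i$ be the conjugacy class of $M_i$. By (RH), the monodromy tuples fill a dense subset of a component $H$ of a hypersurface $\operatorname{tr}(M_1\cdots M_n)=\text{const}$ in $\prod\mathcal C_i$.

The projection $H\to\mathcal C_1\times\mathcal C_2\times\mathcal C_3$ is dominant. Otherwise $H=H'\times\mathcal C_4\times\dots\times\mathcal C_n$. Varying $M_n$ then shows that $M_1\cdots M_{n-1}=\pm1$ on $H$. This condition determines $M_{n-1}$ from the other matrices, so it has codimension at least two, a contradiction.

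The same holds for every system of generators. Hence each $f_\gamma$ is nonconstant, which gives (L1). At a very general point, each triple $(M_1,M_2,M_k)$ is very general in its product of classes. In particular $C_{11}\neq C_{22}$, so $\mathfrak g^1$ is full by (4). By (3), adjacent arcs have nonzero bracket there. So $\mathfrak g^2$ is full by Lemma 4(2).

Finally, write (3) as $c_0+c_+z+c_-z^{-1}=2\cos2\pi\eta(t)$. If $\eta$ were a polynomial, both $2$ and $-2$ would be critical values. The critical values are $c_0\pm2\sqrt{c_+c_-}$, so $c_+c_-=1$. This fails for general $C$. Thus $\mathfrak g^3\neq0$, and the system is large. Theorem 7 completes the proof of Theorem B. ∎

*Proof of Corollary E.* An algebraic solution has a finite braid orbit. By (P), this is impossible if $S$ is indecomposable and $|s_{12}|>2$.

(1) The monodromy is a nonelementary Fuchsian group, the $M_i$ are traceless, and $M_\infty$ is hyperbolic or parabolic. Moreover $s_{ij}=G_{ij}>2$. Distinct Stokes matrices with positive entries above the diagonal are not conjugate by a sign matrix. Apply Theorems B and D.

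(2) Here $n=d+1$ and $V$ has distinct eigenvalues. By [Gu], up to mutations and signs, $s_{ij}=\binom{d+1}{j-i}$. The matrix $S^{-1}S^T$ is a single Jordan block with eigenvalue $(-1)^d$. So both centralizers have dimension $n$. The kernel of $S+S^T$ is zero for even $d$ and a line for odd $d$, so the rank is at least three. Apply Theorem C. A regular orbit in $\mathfrak{so}_{d+1}$ has dimension $\lfloor d^2/2\rfloor$. ∎

## 6. Schlesinger systems of arbitrary rank

We prove Theorem A. The functions $\theta_\gamma$ and the algebra $\mathfrak g$ are defined on the varieties $\mathcal M$. We first show that $\mathfrak g$ is dense at a very general tuple $M\in SL_r^n$, on the variety $\mathcal M$ through $M$.

Let $\gamma=(1,2)$. Take $g=M_1M_2$ diagonal, and put $A=M_1$ and $C=M_k$ with $k\geq3$. Then $g,A,C$ are independent parameters. The conditions on $A$ and $C$ below are unaffected by rescaling them, so we may test them in $GL_r$.

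**Step 1. We have $\mathfrak g^3\neq0$. For every arc, $\theta_\gamma$ is a submersion and $\operatorname{Sym}^2W_\gamma\subset\mathfrak g^2$. For adjacent arcs, $\{W_\gamma,W_\delta\}\neq0$.**

Along the flow of $\gamma$, the functions attached to $\delta=(1,k)$ are, up to the factor $2\pi i$, the logarithms $\eta_j(\tau)$ of the eigenvalues of
$$D^{-1}ADC,\qquad D=\operatorname{diag}(e^{2\pi i\tau_j}),\quad\tau\in\mathbb C^r/\mathbb C(1,\dots,1).$$
We claim that, for general $(A,C)$, the Hessians of the $\eta_j$ at finitely many points $\tau$ span all quadratic forms in $\tau$, and some third derivative is nonzero. For fixed points $\tau$ these are Zariski open conditions. So one example suffices.

Let $J$ have zeros on the diagonal and ones elsewhere. Take $A=a+\epsilon J$ and $C=1+\epsilon J$, where $a$ is diagonal with distinct nonzero entries. Fix $i<j$. Let $d$ be diagonal with $d_i=\epsilon^{-1/2}$, $d_j=\epsilon^{1/2}$ and all other entries $1$. Write $D=D'd^2$ and $z=D'_i/D'_j$. As $\epsilon\to0$,
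$$d\,(D^{-1}ADC)\,d^{-1}\longrightarrow(a+zE_{ji})(1+E_{ij}),$$
locally uniformly in $D'$.

Two eigenvalues of the limit have sum $a_i+a_j+z$ and product $a_ia_j$. Their logarithms depend only on $\log z$. They have branch points, so they are not polynomials in $\log z$. At a general $z$, the Hessian is therefore a nonzero multiple of $(\tau_i-\tau_j)^2$, and the third derivative is nonzero. The forms $(\tau_i-\tau_j)^2$ are a basis of the quadratic forms. This proves the claim for small $\epsilon$.

By analytic continuation, the Hessians at $\tau=0$ of the $\eta_j$ and of their derivatives span all quadratic forms. In particular the fields $v_{\theta_i}$ are independent at $M$, since otherwise these forms would have a common kernel. Lemma 4(1) now gives $\operatorname{Sym}^2W_\gamma\subset\mathfrak g^2$ and $\mathfrak g^3\ne0$. The $\eta_j$ are not all constant, so $\{W_\gamma,W_\delta\}\neq0$ at general $M$. The statements for other arcs follow by changing generators.

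**Step 2. The space $W_\gamma$ and the spaces $W_\delta$, for $\delta$ adjacent to $\gamma$, span the cotangent space.**

Take a tangent vector killed by all of them, and represent it with $\dot g=0$. Use the arcs $T_\gamma^N(1,k)$ and $T_\gamma^N(2,k)$. The powers of $g^2$ are Zariski dense in the diagonal torus of $SL_r$. So the characteristic polynomials of
$$A,\qquad C,\qquad D^{-1}ADC,\qquad D^{-1}A^{-1}gDC\tag5$$
are stationary for every invertible diagonal $D$.

These are linear conditions on $(\dot A,\dot C)$. They have the trivial solutions $([d,A],[d,C])$, with $d$ diagonal. We show that for general $(g,A,C)$ there are no others. By semicontinuity, it suffices to find one triple for which the solution space has dimension $r-1$.

Take $A$ upper bidiagonal, with distinct nonzero diagonal entries $a_i$ and nonzero superdiagonal entries. All entries of $A^{-1}$ above the diagonal are then nonzero. Take $C=b_1w_0b_2$ with all entries nonzero, where $b_1,b_2$ are invertible upper triangular matrices and $w_0$ is the antidiagonal permutation matrix. We use
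$$\operatorname{tr}(D^{-1}ADC)=\sum_{i,j} A_{ij}C_{ji}D_j/D_i .$$

Each $A_{ij}C_{ji}$ with $i\ne j$ is stationary, so $\dot A$ is upper bidiagonal. Its diagonal vanishes because the spectrum of $A$ is stationary. After subtracting a trivial solution, we may assume $\dot A=0$.

The trace of the fourth matrix in (5) now shows that $\dot C$ is upper triangular. The trace of the inverse of the third shows that $C^{-1}\dot CC^{-1}$ is upper triangular. So $Y=b_1^{-1}\dot Cb_2^{-1}$ and $w_0Yw_0$ are both upper triangular, and $Y$ is diagonal. It therefore suffices to show that the diagonal of $\dot C$ vanishes.

The superdiagonal entries $x_1,\dots,x_{r-1}$ of $D^{-1}AD$ are independent variables. For $1<i<r$, the coefficient of $x_{i-1}x_i$ in $\operatorname{tr}\big((D^{-1}ADC)^2\big)$ is $2C_{ii}C_{i+1,i-1}$. Hence $\dot C_{ii}=0$ for these $i$. The equations $\sum\dot C_{ii}=0$ and $\sum a_i\dot C_{ii}=0$ then give $\dot C_{11}=\dot C_{rr}=0$. So $\dot C=0$.

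Return to the very general tuple. For each $k\ge3$ we obtain a diagonal $d_k$ with $\dot M_1=[d_k,M_1]$ and $\dot M_k=[d_k,M_k]$. The first equation determines $d_k$ up to a scalar matrix. So the tangent vector is an infinitesimal conjugation, and it is zero in $T\mathcal M$.

By Steps 1 and 2 and Lemma 4, $\mathfrak g$ is dense at very general $M$.

**Step 3. Passage to a Zariski open set of spectra.**

By Lemma 4(3), density is equivalent to realizing all $3$-jets. This is achieved by finitely many iterated brackets of the functions $\theta_\delta-\theta_\delta(M)$ and $Q(\theta_\delta-\theta_\delta(M))$. Their jets at $M$ are algebraic functions of $M$. So density holds on a nonempty Zariski open set $\Omega\subset SL_r^n$. Shrink $\Omega$ so that $\theta_\delta$ is a submersion on $\mathcal M$ for each of the finitely many standard arcs.

For spectra in a nonempty Zariski open set, all tuples with these spectra are irreducible, each local monodromy has distinct eigenvalues, and $\Omega$ meets every component of the variety of such tuples. Then (RH) gives (L2).

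On each component of $\mathcal M$, the characteristic polynomial of $M_iM_j$ is a submersion on a nonempty Zariski open set. The image of that set contains a Zariski open set, hence a polynomial with distinct roots of modulus one. So $\theta_{(i,j)}$ has real points on each component. Every arc is a pure braid translate of a standard arc, so the same holds for every arc. The real points are not contained in a proper analytic subset, so by (RH) they meet every chart. This is (L1).

The system is therefore large, and Theorem 7 proves Theorem A. All the systems in Theorem D are now known to be large, so Theorem 7 also proves D(1) and D(3). ∎
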